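# The self-energy of the non-relativistic electron with spin has ultraviolet exponent 4/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider one electron with the Pauli kinetic energy, coupled to the quantized radiation field with a sharp ultraviolet cutoff $\Lambda$. Lieb and Loss placed its self-energy between $c\Lambda$ and $C\Lambda^{3/2}$. We prove that it equals $\Lambda^{4/3+o(1)}$ for every fixed positive coupling constant.

## 1. Introduction

On $L^2(\mathbb R^3;\mathbb C^2)\otimes\mathcal F$, with $\mathcal F$ the photon Fock space, let
$$H_\Lambda=\tfrac12\big[\sigma\cdot(p+\sqrt\alpha\,A_\Lambda(x))\big]^2+H_f,\qquad H_f=d\Gamma(|k|),$$
$$A_\Lambda(x)=(2\pi)^{-3/2}\sum_{i=1,2}\int_{|k|\le\Lambda}\frac{\varepsilon_i(k)}{\sqrt{2|k|}}\big(a_i(k)e^{ikx}+a_i^*(k)e^{-ikx}\big)dk .$$
The self-energy $E(\Lambda)$ is the infimum of the quadratic form of $H_\Lambda$ over unit vectors in the form domain of $p^2+H_f$. Throughout, $\alpha>0$ is fixed and constants may depend on it.

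**Previous results.** Lieb and Loss [LL] raised the problem of finding the growth of the self-energy as $\Lambda\to\infty$.

For a *spinless* particle they gave bounds of orders $\Lambda^{3/2}$ and $\Lambda^{12/7}$. Bach and Hach [BH] analysed the minimum over product states. Futakuchi [F] recently proved that the true spinless energy is asymptotic to an explicit multiple of $\Lambda^{12/7}$.

For the electron *with spin*, the best bounds I know are those stated in [LL, Theorem 1.7]:
$$c\Lambda\le E(\Lambda)\le C\Lambda^{3/2}.$$
We improve both and determine the exponent.

**Theorem 1.** For every $\epsilon>0$ and all sufficiently large $\Lambda$,
$$\Lambda^{4/3}\exp\big(-(\log\log\Lambda)^{3001}\big)\le E(\Lambda)\le\Lambda^{4/3+\epsilon}.$$
In particular, $\log E(\Lambda)/\log\Lambda\to4/3$.

The subpolynomial factors are not optimized, and no leading constant is claimed.

By scaling, $H_\Lambda$ is unitarily equivalent to $\Lambda\big(\frac\Lambda2D^2+H_f\big)$, where
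$$A=\sqrt\alpha\,A_1,\qquad p_A=p+A,\qquad D=\sigma\cdot p_A .$$
With $B=\operatorname{curl}A$ we have
$$D^2=p_A^2+\sigma\cdot B.\tag{1.1}$$
The lower bound comes from an uncertainty principle. Put $\eta(N)=\exp(-(\log\log N)^{3001})$.

**Theorem 2.** There is $N_0$ such that, if $N\ge N_0$, $\|\Psi\|=1$ and $\langle\Psi,H_f\Psi\rangle\le N$, then $\|D\Psi\|\ge\eta(N)/N$.

To deduce the lower bound, take $N=E(\Lambda)/\Lambda+N_0$ and a state of scaled energy at most $N$. Theorem 2 gives $N^3\ge\Lambda\eta(N)^2/2$. Either $N\ge\Lambda$ or $\eta(N)\ge\eta(\Lambda)$, and the bound follows in both cases.

**Method.** We view Weyl operators as *shifts* of a Gaussian field in a Schrödinger representation, as does Hiroshima [H]. In [H] this turns the phases $e^{-i\int A}$ into positivity preserving operators and yields a Perron–Frobenius theorem for the spinless model. With spin, that positivity is lost.

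We obtain positivity from (1.1) instead. Shifting $A$ in the direction $-B$ changes $D$ by $-\sigma\cdot B=p_A^2-D^2$, which is positive on approximate zero modes. We use such shifts to show that a state violating Theorem 2 lives on a set of volume $N^{1+o(1)}$. An estimate on its current then excludes this.

The upper bound uses a state guided along a twisted magnetic flux tube. It carries a phase of the type $e^{-i\int A}$, whose field energy is proportional to the length of the tube.

Several ingredients have antecedents. The use of (1.1) on zero modes is standard; see [FL]. The phase along a line occurs as a gauge transformation in [LL]. Lemma 3 is modelled on Loewner's theory of operator monotone functions, and Lemma 4 on transportation–information inequalities [GLWY]. Using the current as the gradient of the energy with respect to $A$ is familiar from Wegner estimates [EH].

## 2. The Schrödinger representation

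Photons with $|k|>1$ decouple, and we discard them. Then $\mathcal F=L^2(\mathbb P)$, where under $\mathbb P$ the field $A$ is a smooth, stationary, centred Gaussian field with covariance multiplier
$$\frac{\alpha}{2|k|}1_{|k|\le1}\,\delta^\perp(k),\qquad \delta^\perp(k)=1-\frac{k\otimes k}{|k|^2}.$$
A state is a function $\Psi_A(x)$. Norms without a subscript include the expectation over $A$. The norms $\|\cdot\|_q$ are $L^q$ norms in $x$ only.

Let $\mathfrak h$ be the space of real, divergence-free $L^2$ fields with Fourier support in the unit ball. Let $\mathsf P$ be the projection onto $\mathfrak h$, let $\omega=|p|$, and let $\nabla_A$ be the gradient along $\mathfrak h$. We use the following standard facts; see [B] for the Gaussian ones.

**(F1)** $\langle\Psi,H_f\Psi\rangle=\frac\alpha2\|\nabla_A\Psi\|^2$.

**(F2)** The semigroup $S_t=e^{-tH_f}$ satisfies $S_tF(A)=\mathbb E'F(A_t)$, where
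$$A_t=e^{-t\omega}A+(1-e^{-2t\omega})^{1/2}A'$$
and $A'$ is an independent copy of $A$. The pair $(A,A_t)$ is exchangeable, and $\nabla_AS_t=e^{-t\omega}S_t\nabla_A$.

**(F3)** $\|(\int A\cdot g)F\|^2\le C(\|F\|^2+\|\nabla_AF\|^2)\int_{|k|\le1}|\hat g|^2|k|^{-2}dk$.

**(F4)** The Cameron–Martin norm is $\|g\|_{CM}=\sqrt{2/\alpha}\,\|\omega^{1/2}g\|_2\ge c\|\omega g\|_2$. The Cameron–Martin $u$-neighbourhood of an event of probability at least $\frac12$ has probability at least $1-e^{-u^2/2}$. Measurable functions that are Lipschitz in this norm are weakly differentiable and satisfy Gaussian concentration.

Call a state *elementary* if it is a finite sum of $C_c^\infty$ spinors times polynomials in variables $\int A\cdot g$, with $g$ Schwartz. Elementary states form a form core.

## 3. The upper bound

Let $n\ge1$, let $h>0$ be small, and fix an integer $k\ge6$. Constants in this section depend on $k$. Write $x=(h^2y,s)$ with $y\in\mathbb R^2$, and set
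$$a(x)=\big(h^{-4}x_2,\ -h^{-4}x_1,\ h^{-5}(x_1^2+x_2^2)-h^{-1}\big).$$
Then $h^2\sigma\cdot(p+a+A)=D_\perp+hV+h^2\mathcal R$, where
$$D_\perp=\sigma_1(p_{y_1}+y_2)+\sigma_2(p_{y_2}-y_1),\quad V=\sigma_3(|y|^2-1),\quad \mathcal R=-i\sigma_3\partial_s+\sigma\cdot A(h^2y,s).$$

Let $\mathcal P$ be the space of polynomial spinors times $e^{-|y|^2/2}$. It is spanned by eigenfunctions of the Landau operator $D_\perp^2$. The kernel $\mathcal K$ of $D_\perp$ in $\mathcal P$ has the orthonormal basis
$$e_q=c_q(y_1+iy_2)^qe^{-|y|^2/2}\tbinom10,\qquad q\ge0.$$
Let $\Pi$ be the projection onto $\mathcal K$. Then $D_\perp$ is bijective on $(1-\Pi)\mathcal P$, and
$$\Pi\sigma_3=\sigma_3\Pi=\Pi,\qquad \Pi Ve_q=qe_q.$$

**Step 1: a formal solution.** Expand $A(h^2y,s)$ in its Taylor series. We solve
$$\big(D_\perp+hV+h^2(\mathcal R-\mu\sigma_3)\big)u=0\tag{3.1}$$
in formal series $u=\sum h^iu_i$ and $\mu=\sum h^i\mu_i$. The coefficients will be polynomials in finitely many variables $\partial^\beta A(0,s)$, with values in $\mathcal P$ and $\mathbb C$ respectively.

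Write $u=e_0+v+u^\perp$, where $v\in\mathcal K\ominus e_0$ and $u^\perp\in(1-\Pi)\mathcal P$ are $O(h)$. Equation (3.1) is equivalent to
$$D_\perp u^\perp=-(1-\Pi)\big(hV+h^2(\mathcal R-\mu\sigma_3)\big)u,$$
$$\Pi Vv-h\mu e_0=-\Pi Vu^\perp-h\Pi\mathcal Ru+h\mu v .$$
At order $h^i$, the first equation determines $u_i^\perp$ from earlier coefficients. The second then determines $v_i$ and $\mu_{i-1}$.

We can make $\mu$ real. Put $J=\langle u,\sigma_3u\rangle_{L^2(dy)}=1+O(h)$. Pairing (3.1) with $u$ and taking imaginary parts gives $\partial_sJ=-2J\operatorname{Im}\mu$. Hence $(J^{-1/2}u,\operatorname{Re}\mu)$ is another formal solution of the same type.

Truncate this solution after order $h^k$, and call the result $(u,\mu)$. Taylor's theorem, stationarity and finiteness of Gaussian moments give
$$u=e_0+O(h),\qquad \big(\sigma\cdot(p+a+A)-\mu\sigma_3\big)u=O(h^{k-1})\tag{3.2}$$
in $L^2(dy\,d\mathbb P)$, uniformly in $s$.

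**Step 2: a band-limited tube.** We have $a=\operatorname{curl}G$ for a cubic polynomial $G(x_1,x_2)$ with coefficients $O(h^{-5})$. Choose a real Schwartz function $\phi$ with Fourier support in the unit ball and $\phi(x)=1+O(|x|^{k+1})$. One is obtained by multiplying such a band-limited function, nonzero at $0$, by a Taylor polynomial of its reciprocal. Put
$$a_*=\operatorname{curl}\big(G\,\phi(x_1,x_2,hx_3/n)\big)\in\mathfrak h .$$
Then
$$\|a_*\|_2^2\le Cnh^{-11},\qquad |a_*-a|\le Ch^{k-5}\langle y\rangle^{k+3}\quad\text{for }|s|\le n.\tag{3.3}$$
The Weyl operator that shifts $A$ to $A+a_*$ transforms $H_f$ into a form bounded by $2H_f+C\|a_*\|_2^2$.

**Step 3: the trial state.** Take $\zeta\in C_c^\infty(-1,1)$ with $\|\zeta\|_2=1$, and set
$$\Psi=h^{-2}n^{-1/2}\zeta(s/n)\exp\Big(-i\int_0^s\mu(s')ds'\Big)u(y,s).$$
By (3.2) and (3.3),
$$\|\Psi\|=1+O(h),\qquad\|\sigma\cdot(p+a_*+A)\Psi\|\le C(n^{-1}+h^{k-5}).$$

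Let $c_\beta(s')$ denote the partial derivatives of $\mu(s')$ with respect to its finitely many variables. The gradient $\nabla_A\int_0^s\mu$ is the projection $\mathsf P$ of a sum of derivatives of line densities $c_\beta1_{[0,s]}$ on the $x_3$-axis. Since $\mathsf P$ restricts to bounded frequencies, Plancherel's theorem in $x_3$ gives
$$\Big\|\nabla_A\int_0^s\mu\Big\|_2^2\le C\sum_\beta\int_{-n}^n|c_\beta(s')|^2ds'\qquad(|s|\le n).$$
All moments of $c_\beta$, $u$ and $\nabla_Au$ are bounded uniformly in $s$. Hence $\|\nabla_A\Psi\|^2\le Cn$, and
$$E(\Lambda)/\Lambda\le C\big(\Lambda n^{-2}+\Lambda h^{2k-10}+nh^{-11}\big).$$
Choose $n=\Lambda^{1/3}$, $h=\Lambda^{-\epsilon/12}$ and $k$ large. This proves the upper bound. ∎

## 4. A lemma on positive pencils

Let $D$ be a closed symmetric operator and $W$ a bounded symmetric operator on a Hilbert space. Let $[\phi]=\|w^{1/2}\phi\|$ for an operator $0\le w\le1$. Assume
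$$|\langle\phi,W\phi'\rangle|\le M[\phi][\phi'],\qquad \langle\phi,W\phi\rangle\ge M^{-1}[\phi]^2-2\|D\phi\|^2-\epsilon_0\|\phi\|^2,\tag{4.1}$$
the second inequality being required for $\phi\in\operatorname{Dom}D$.

**Lemma 3.** There are absolute constants $M_0,\gamma_0,C$ with the following property. Let $M\ge M_0$, $0<\tau\le M^{-2}$ and $0<\gamma\le\gamma_0$. For $|t|\le\tau$ let $\psi_t\in\operatorname{Dom}D$ and $\xi_t=(D+tW)\psi_t$. Suppose
$$\|\psi_t-\psi_s\|\le\mathcal N|t-s|,\qquad\|\xi_t-\xi_0\|\le\mathcal D .$$
Put $\mathcal E^2=\mathcal N\mathcal D+\mathcal D^2+\epsilon_0\mathcal N^2$ and $r=\tau\gamma^2M^{-4}$. Then for each integer $n\ge1$ there is $t\in[r/2,r]$ with
$$[\psi_t-\psi_0]\le C\big(\gamma[\psi_0]+nM^2\mathcal E+2^{-n}\mathcal N\big).$$

*Proof.* Fix $0<\rho\le\tau/2$. On $[-\tau,\tau]$ define
$$\beta=1-\frac{t^2}{\tau^2},\qquad b=\frac{\beta^2}{t^2+\rho^2},\qquad q=-\frac{b'}{2t}=\frac{b+2\beta/\tau^2}{t^2+\rho^2}.$$
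Then $0\le q\le C\beta(t^2+\rho^2)^{-2}$, the integral $Q=\int q$ is comparable to $\rho^{-3}$, and
$$2b+tb'=2\rho^2q-4\beta/\tau^2 .\tag{4.2}$$

A bar denotes the average with density $q/Q$. Put $a_t=\psi_t-\bar\psi$ and $u=\overline{t\psi_t}=\overline{ta_t}$. We have $\|a_t\|\le C\mathcal N(|t|+\rho)$. Since $\int t^2q^2/b\le C\rho^{-3}$, the Cauchy–Schwarz inequality gives
$$Q\,|||u|||^2\le C\int b\,|||a_t|||^2dt\tag{4.3}$$
for each of the seminorms $[\cdot]$, $\|\cdot\|$ and $\|D\cdot\|$. Averaging the definition of $\xi_t$ gives $\bar\xi=D\bar\psi+Wu$, so
$$(D+tW)a_t=\xi_t-\bar\xi+W(u-t\bar\psi).\tag{4.4}$$

The function $b\langle a_t,(D+tW)a_t\rangle$ is Lipschitz and vanishes at $\pm\tau$. Integrating its derivative yields
$$\int b\langle a,Wa\rangle=-\operatorname{Re}\int\langle2b\dot a+b'a,(D+tW)a\rangle .$$
Insert (4.4) and integrate the term containing $W(u-t\bar\psi)$ by parts. Using (4.2), $\int qa=0$ and $\int b'a=-2Qu$, we obtain
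$$\int b\langle a,Wa\rangle+2Q\langle u,Wu\rangle=\frac4{\tau^2}\operatorname{Re}\int\beta\langle a,W\bar\psi\rangle-\operatorname{Re}\int\langle2b\dot a+b'a,\xi-\bar\xi\rangle .$$

Let $I=\int b[a]^2$. The right side is at most
$$CM\tau^{-1/2}I^{1/2}[\bar\psi]+C\mathcal N\mathcal D/\rho.$$
By (4.1) and (4.3), the left side is at least
$$I/M-C\int b\big(\|Da\|^2+\epsilon_0\|a\|^2\big).$$
We have $\int b\|a\|^2\le C\mathcal N^2$. Also $\|W\phi\|\le M[\phi]$, so (4.3) and (4.4) give
$$\int b\|Da\|^2\le C\mathcal D^2/\rho+CM^2\big(\tau^2I+\tau[\bar\psi]^2\big).$$
Since $\tau\le M^{-2}$, the terms containing $I$ can be absorbed. Thus $I\le CM^4[\bar\psi]^2/\tau+CM\mathcal E^2/\rho$. Writing $\bar\psi^\rho$ for $\bar\psi$, we conclude that
$$\Big(\frac1{2\rho}\int_{-\rho}^\rho[\psi_t-\bar\psi^\rho]^2dt\Big)^{1/2}\le CM^2\big(\sqrt{\rho/\tau}\,[\bar\psi^\rho]+\mathcal E\big).\tag{4.5}$$

Now let $\rho_i=2^{-i}r$ for $0\le i\le n$, and let $K=\max_i[\bar\psi^{\rho_i}]$. Comparing (4.5) at consecutive scales gives
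$$[\bar\psi^{\rho_i}-\bar\psi^{\rho_{i+1}}]\le C(2^{-i/2}\gamma K+M^2\mathcal E).$$
Moreover $[\bar\psi^{\rho_n}-\psi_0]\le C2^{-n}\mathcal N$. Therefore
$$\max_i[\bar\psi^{\rho_i}-\psi_0]\le C(\gamma K+nM^2\mathcal E+2^{-n}\mathcal N).$$
For small $\gamma_0$ we may replace $K$ by $[\psi_0]$ on the right. Applying (4.5) with $\rho=r$ finishes the proof. ∎

## 5. Setup for Theorem 2

Suppose Theorem 2 fails along a sequence $N\to\infty$. All statements below are for large $N$ in this sequence. Put
$$\ell=\log N,\qquad\eta=\eta(N),\qquad\delta=\eta/N .$$
We may assume that $\Psi$ is elementary, is supported in $|x|\le N^2$, and satisfies
$$\|\Psi\|=1,\qquad\|D\Psi\|\le C\delta,\qquad\|\nabla_A\Psi\|^2\le CN.\tag{5.1}$$
To arrange the support condition, take translates $\zeta_u$ of a smooth bump of radius $N^2$ with $\int\zeta_u^2\,du=1$. Since $N^{-2}\le\delta$,
$$\int\big(\delta^{-2}\|D\zeta_u\Psi\|^2+N^{-1}\|\nabla_A\zeta_u\Psi\|^2\big)du\le C\int\|\zeta_u\Psi\|^2du .$$
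Select a suitable $u$, translate the particle and the field, and normalize.

Let $\varrho=|\Psi_A(x)|^2$, and let $\nu$ be the probability measure $\|\Psi_A\|_2^2\,d\mathbb P$.

### Parameters and regular points

We use two values of a parameter $m$, namely $m_1=\log\ell$ and $m_2=\ell$. For either value set
$$\kappa=m^{-16},\qquad M=m^{50},\qquad L=M^{15},\qquad R=L\ell^4 .$$
Subscripts 1 and 2 indicate the choice of $m$. Every fixed power of $\ell$ is $\eta^{-o(1)}$, and so is $\exp(L_1^4)=\exp(m_1^{3000})$.

Fix a function $0\le\chi_0\le1$ of Gevrey class 2 that vanishes on $(-\infty,1]$ and equals 1 on $[2,\infty)$. Put
$$\chi(k)=\chi_0(|k|/\kappa)\,\chi_0((1-|k|)/\kappa),$$
and let $\Gamma$ be the convolution kernel of $\chi\delta^\perp$. Derivatives of order $i$ of this multiplier are bounded by $C(C/\kappa)^i(i!)^2$. Integrating by parts and optimizing over $i$ gives
$$|\Gamma(x)|\le Ce^{-c\sqrt{\kappa|x|}}.\tag{5.2}$$

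Define $B^\flat=(1-\chi(p))B$ and $\tilde B=\chi(p)\omega A$. Let $b_m(x)^2$ be the average of $|B|^2$ over the ball of radius $m$ about $x$, and let $b_*^2=\mathbb E|B(0)|^2$. Set
$$\mathsf r_m(x;A)=\max\Big\{\frac{|B|}m,\ \frac{|\operatorname{curl}B|}m,\ \frac{|\tilde B|}m,\ m^7|B^\flat|,\ 8\Big(1-\frac{b_m}{b_*}\Big)\Big\}(x).$$
Call $x$ **$m$-regular** if $\mathsf r_m(x;A)<4$. We need two properties.

**(R1)** $\mathbb P(\sup_{|x|\le1}\mathsf r_m\ge1)\le Ce^{-cm^2}$.

Indeed, $B$, $\operatorname{curl}B$, $\tilde B$ and their derivatives have variance $O(1)$, while $B^\flat$ and its derivatives have variance $O(\kappa)$. Sobolev's inequality and Gaussian concentration handle these four entries. The variable $b_{m-1}(0)$ has second moment $b_*^2$ and Cameron–Martin Lipschitz constant $O(m^{-3/2})$. Since $b_m(x)\ge(1-1/m)^{3/2}b_{m-1}(0)$ for $|x|\le1$, concentration handles the last entry too.

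**(R2)** Shifting $A$ by a Cameron–Martin vector $g$ changes $\mathsf r_m$ by at most 1 outside a union of at most $Cm^{14}\|\omega g\|_2^2$ unit balls.

Indeed, each of the four fields changes by a band-limited function $F$ with $\|F\|_2\le\|\omega g\|_2$. Sobolev's inequality gives $\sum_{z\in\mathbb Z^3}\sup_{|x-z|\le1}|F|^2\le C\|\omega g\|_2^2$. The change in $b_m$ satisfies the same bound. Now apply Chebyshev's inequality.

### The field is close to a vacuum configuration

Let $\mathcal G_a$ be the event on which the following two conditions hold.

1. $\mathsf r_{m_2}<a$ on $\{|x|\le N^3\}$.
2. For each $y\in\mathbb Z^3$ with $|y|\le2N^2$, the set $\{x:|x-y|\le2L_2,\ \mathsf r_{m_1}(x)\ge a\}$ is covered by at most $\ell^3$ open unit balls.

Then $\mathbb P(\mathcal G_2)\to1$. Condition 1 follows from (R1) and a union bound. For condition 2, (R1) shows that $\mathsf r_{m_1}<1$ throughout a given ball of radius $2L_2$ with probability at least $\frac12$. By (F4) with $u=\ell$ and (R2), the condition fails at a given $y$ with probability at most $e^{-\ell^2/2}$. A union bound applies again.

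Put $d_0=\ell^2\sqrt N$ and
$$d(A)=\inf\{\|\omega g\|_2:\ g\in\mathfrak h,\ A-g\in\mathcal G_3\},$$
$$\Omega_0=\{|B(x)|\le N\langle x\rangle^2\text{ for all }x\},\qquad\Omega=\Omega_0\cap\{d<d_0\}.$$
The conditions defining $\mathcal G_3$ are open, so the infimum can be taken over a countable set and $d$ is measurable.

**Lemma 4.** $\nu(\Omega)\to1$.

*Proof.* By (F3) and Sobolev's inequality,
$$\mathbb E_\nu\sum_z\langle z\rangle^{-4}\sup_{|x-z|\le1}|B|^2\le CN.$$
Hence $\nu(\Omega_0)\to1$.

Let $F=\min(1,d/d_0)$ and $T=N^4$. We have $\|\omega^{-1}\nabla_AF\|_2\le1/d_0$, so (F2) gives $\|\nabla_AS_tF\|_2\le\min(1,1/t)/d_0$. The gradient of the density of $\nu$ has $L^1(\mathbb P)$ norm at most $C\sqrt N$. By (F1),
$$|\mathbb E_\nu F-\mathbb E_\nu S_TF|\le\frac{C\sqrt N}{d_0}\int_0^T\min(1,1/t)\,dt\le\frac C\ell .$$

Now take $A\sim\nu$ and $A'\sim\mathbb P$ independent. By (F3), the four fields associated with $A_T-A'$, and their derivatives, have second moments $O(NT^{-3})$. Their suprema over $|x|\le2N^3$ therefore have second moments $O(N^{10}T^{-3})=O(N^{-2})$.

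Since $A'\in\mathcal G_2$ with probability tending to 1, also $A_T\in\mathcal G_3$ with probability tending to 1. Thus $\mathbb E_\nu S_TF\to0$, and $\nu(d\ge d_0)\le\mathbb E_\nu F\to0$. ∎

## 6. A local estimate from shifts of the field

Fix $m\in\{m_1,m_2\}$. Call $y\in\mathbb Z^3$ **$m$-good** for $A$ if $A\in\Omega_0$, $|y|\le2N^2$, and every point within distance $R$ of $y$ is $m$-regular. Define
$$w_y(x)=\exp\big(-\langle(x-y)/L\rangle^{1/2}\big),\qquad f_y(x)=-\sum_{z\in\mathbb Z^3,\ |z-y|\le R}w_y(z)\Gamma(x-z)B(z).$$
The field $f_y\in\mathfrak h$ is a band-limited approximation of $-w_yB$.

**Lemma 5.** If $y$ is $m$-good for $A$, then (4.1) holds on $L^2(\mathbb R^3;\mathbb C^2)$ with $D=\sigma\cdot p_A$, $W=\sigma\cdot f_y$, $w=w_y$ and $\epsilon_0=N^{-10}$.

*Proof.* Drop the index $y$. We have
$$|\log w(z)-\log w(x)|\le\min\big(|x-z|/L,\sqrt{|x-z|/L}\big).$$
Together with (5.2), this gives $|f|\le Cm\kappa^{-3}w\le Mw$. This is the first inequality in (4.1).

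Let $|x-y|\le R/2$. Replacing $w(z)$ by $w(x)$ in $f(x)$ produces an error at most $Cm\kappa^{-4}L^{-1}w(x)$. Extending the sum to $\mathbb Z^3$ then produces an error at most $N^{-1}w(x)$, by (5.2) and $A\in\Omega_0$. Poisson summation gives $\sum_z\Gamma(x-z)B(z)=B(x)-B^\flat(x)$. Therefore
$$|f+wB|\le5m^{-7}w\qquad\text{for }|x-y|\le R/2.\tag{6.1}$$

Next let $\phi$ be supported in this ball. Use $B_k=i\sum_{a,b}\epsilon_{abk}(p_A)_a(p_A)_b$ in $\sum_k\langle B_k\phi,B_k\phi\rangle$ and integrate by parts. Since $|B|,|\operatorname{curl}B|\le4m$,
$$\int|B|^2|\phi|^2\le Cm\big(\|p_A\phi\|_2^2+\|\phi\|_2\|p_A\phi\|_2\big).$$
Also $b_m\ge b_*/2$ and $\|\nabla|\phi|^2\|_1\le2\|\phi\|_2\|p_A\phi\|_2$. Moving the ball average from $|B|^2$ to $|\phi|^2$ gives
$$\tfrac14b_*^2\|\phi\|_2^2\le\int b_m^2|\phi|^2\le\int|B|^2|\phi|^2+Cm^3\|\phi\|_2\|p_A\phi\|_2 .$$
Consequently $\|p_A\phi\|_2^2\ge cm^{-6}\|\phi\|_2^2$.

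For general $\phi$, let $\zeta$ be $\sqrt w$ times a cutoff that equals 1 for $|x-y|\le R/4$ and vanishes for $|x-y|\ge R/2$. We can arrange $|\nabla\zeta|\le C\sqrt w/L$. By (1.1),
$$-\langle\zeta\phi,\sigma\cdot B\,\zeta\phi\rangle\ge cm^{-6}\|\zeta\phi\|_2^2-2\|D\phi\|_2^2-CL^{-2}[\phi]^2 .$$
Combine this with (6.1) and with $w\le e^{-\ell^2/2}$ for $|x-y|\ge R/4$. The second inequality in (4.1) follows. ∎

**Proposition 6.** Let $(m,\tau,\varepsilon)$ be either $(m_1,M_1^{-2},M_1^{-1})$ or $(m_2,L_2^{-4},L_2^{-4})$. Let $\lambda_y(A)\in[0,1]$ be measurable weights that vanish unless $y$ is $m$-good. Let $\theta_y(x;A)\in[0,1]$ be measurable, 1-Lipschitz in $x$, and supported in $|x-y|\le L$. Then
$$\mathbb E\sum_y\lambda_y\int\theta_y^2\varrho\ \le\ \varepsilon\,\mathbb E\sum_y\lambda_y\int w_y\varrho+\frac{M^{19}}{\tau^2\varepsilon^5}\,\mathbb E\sum_y\lambda_y\int|\nabla\theta_y|^2\varrho+\eta^{1/5}.$$

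*Proof.* **Step 1: local Gaussian coordinates.** Put $c_\alpha=\sqrt{\alpha/2}$. On an enlarged probability space we can write
$$A=c_\alpha\sum_{z\in\mathbb Z^3}\Gamma(\cdot-z)Z_z+A'',$$
where the $Z_z$ are independent standard Gaussian vectors in $\mathbb R^3$ and $A''$ is an independent Gaussian field. This is possible because, by Poisson summation, the sum has covariance multiplier $\frac\alpha2\chi^2\delta^\perp$, which is at most that of $A$.

Given $A$, the vector $Z_z$ has mean $\tilde B(z)/c_\alpha$ and covariance at most 1. Write $\partial_z$ for the gradient in $Z_z$. The sampling theorem gives
$$\sum_z\|\partial_z\Psi\|^2\le c_\alpha^2\|\nabla_A\Psi\|^2\le CN.$$

**Step 2: regularization.** Let $E_z$ denote integration over $Z_z$, and define
$$\mathsf N=\sum_z(1-E_z),\qquad\Phi=(1+\delta\mathsf N)^{-1}\Psi,\qquad\Xi=D\Phi .$$
These vectors lie in a finite sum of Wiener chaoses, where $\mathsf N$ is bounded. In the Hermite basis, $\mathsf N$ and $\sum\partial_z^*\partial_z$ are diagonal, and the first is at most the second. Hence
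$$\|\Phi-\Psi\|^2\le C\delta N=C\eta,\qquad\sum_z\|\partial_z\Phi\|^2\le CN.\tag{6.2}$$

The commutators $[Z_z,E_z]$ are bounded, so $\|[\mathsf N,D]\|\le C\sup_x\sum_z|\Gamma(x-z)|\le M$. The identity $(1+\delta\mathsf N)\Xi=D\Psi+\delta[\mathsf N,D]\Phi$ now gives
$$\|\Xi\|\le CM\delta,\qquad\langle\Xi,\mathsf N\Xi\rangle\le CM^2\delta.\tag{6.3}$$

**Step 3: the shifts.** For $|t|\le\tau$, let $T_{y,t}$ replace $Z_z$ by $Z_z+tv_z$ on the block $|z-y|\le R$, where $v_z=-w_y(z)B(z)/c_\alpha$. This sends $A$ to $A+tf_y$.

With all other variables fixed, $T_{y,t}$ is affine on the block, with linear part $1+tK$. Here $K$ is multiplication by $w_y$ composed with a contraction on $\ell^2$. Thus $\|K\|\le1$, the trace norm of $K$ is at most $CL^3$, and
$$|\det(1+tK)|\ge e^{-C\tau L^3}.$$

Let $\mathcal Z_y$ be the event $\sum_{|z-y|\le R}w_y(z)|Z_z|\le m^2L^3$. If $y$ is good for $A$, Step 1 and Markov's inequality give $\mathbb P(\mathcal Z_y\mid A)\ge\frac12$. When $y$ is good and $\mathcal Z_y$ holds, the ratio of the Gaussian densities at $Z$ and at $Z+tv$ is
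$$\exp\big(tZ\cdot v+t^2|v|^2/2\big)\le\exp(C\tau m^3L^3).$$
A change of variables therefore gives, for $F\ge0$,
$$\mathbb E\big[\lambda_y1_{\mathcal Z_y}F\circ T_{y,t}\big]\le e^{\tau L^4}\,\mathbb EF\le\eta^{-o(1)}\,\mathbb EF.\tag{6.4}$$

**Step 4: application of Lemma 3.** Work in the Hilbert space
$$\bigoplus_yL^2\big(\lambda_y1_{\mathcal Z_y}d\mathbb P;\,L^2(\mathbb R^3;\mathbb C^2)\big).$$
Let $D$, $W$, $w$ and $\theta$ act on the $y$-th component as $\sigma\cdot p_A$, $\sigma\cdot f_y$, $w_y$ and $\theta_y$. Lemma 5 gives (4.1). Put $\psi_t=(\Phi\circ T_{y,t})_y$. Then
$$\xi_t=(D+tW)\psi_t=(\Xi\circ T_{y,t})_y .$$

At good points $|v|^2\le Cm^2L^3$, and each $z$ lies in at most $CR^3$ blocks. So (6.2) and (6.4) allow us to take $\mathcal N=\eta^{-o(1)}\sqrt N$.

Let $Q_y=1-\prod_{|z-y|\le R}E_z$, so that $Q_y\le\sum_{|z-y|\le R}(1-E_z)$. Since
$$\Xi\circ T_{y,t}-\Xi=(Q_y\Xi)\circ T_{y,t}-Q_y\Xi,$$
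(6.3) and (6.4) allow us to take $\mathcal D=\eta^{-o(1)}\sqrt\delta$. It follows that $\mathcal E\le\eta^{1/4-o(1)}$.

Write $O_*$ for any quantity bounded by $\eta^{1/4-o(1)}$. Put $X=[\psi_0]$ and $Y=\||\nabla\theta|\psi_0\|$. Then $X^2\le CL^3$ and $[\xi_0]=O_*$. Since $w\ge\frac14$ on the support of $\theta$, also $Y\le2X$.

Apply Lemma 3 with $n=\lceil2\ell\rceil$ and $\gamma=c_0\varepsilon M^{-2}$, where $c_0$ is a small constant. Then $r=c_0^2\tau\varepsilon^2M^{-8}\ge\ell^{-C}$, and for some $t\in[r/2,r]$,
$$[\psi_t-\psi_0]\le C\gamma X+O_*.\tag{6.5}$$

**Step 5: testing the equation.** By symmetry of $D$,
$$t\langle\theta^2\psi_0,W\psi_t\rangle=\langle\theta^2\psi_0,\xi_t\rangle-\langle\theta^2\xi_0-2i\theta(\sigma\cdot\nabla\theta)\psi_0,\psi_t\rangle .$$
The right side has modulus at most $CXY+O_*$. With (6.5), this gives
$$\langle\theta\psi_0,W\theta\psi_0\rangle\le CM\gamma X^2+CXY/r+O_*.$$
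Apply the second inequality in (4.1) to $\theta\psi_0$, noting that $\|D\theta\psi_0\|\le Y+O_*$. For small $c_0$ we get
$$\|\theta\psi_0\|^2\le CM^2\gamma X^2+\frac{CM}rXY+O_*\le\frac\varepsilon2X^2+\frac{CM^{18}}{\tau^2\varepsilon^5}Y^2+O_* .$$

By (6.2), replacing $\Phi$ by $\Psi$ costs another $O_*$. Finally, drop $1_{\mathcal Z_y}$ on the right and use $\mathbb P(\mathcal Z_y\mid A)\ge\frac12$ on the left. ∎

## 7. The electron lives on a small set

**Proposition 7.** There is a random set $\mathcal S(A)$ such that
$$\mathbb E\int_{\mathcal S^c}\varrho\le C\ell^{-750},$$
and such that, for $A\in\Omega$, the set $\mathcal S$ is covered by $\ell^CN$ unit balls.

*Proof.* **Step 1: ordinary regions carry little mass.** Take $m=m_1$. For $A\in\Omega_0$, let $\mathcal V$ be the set of $x$ with $|x|\le N^2$ such that all points within distance $3R$ of $x$ are $m_1$-regular. For $A\notin\Omega_0$, let $\mathcal V$ be empty. Put
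$$\lambda(x)=\exp\Big(-\tfrac12\sqrt{\operatorname{dist}(x,\mathcal V)/L}\Big),\qquad\lambda_y=\lambda(y)\,1_{\operatorname{dist}(y,\mathcal V)\le2R}.$$
If $\lambda_y\ne0$, then $y$ is good. Choose $\theta_y=1$ for $|x-y|\le L/2$, with $|\nabla\theta_y|\le2/L$.

Since $\lambda(y)\le\lambda(x)e^{\frac12\sqrt{|x-y|/L}}$, we have
$$\sum_y\lambda_yw_y\le CL^3\lambda,\qquad\sum_y\lambda_y\theta_y^2\ge cL^3\big(\lambda-e^{-\ell^2/2}\big).$$
Moreover $M^{19}\tau^{-2}\varepsilon^{-5}L^{-2}=M^{-2}$. For $U=\mathbb E\int\lambda\varrho$, Proposition 6 therefore gives $U\le CU/M+C\eta^{1/5}$. Hence
$$\mathbb E\int_{\mathcal V}\varrho\le C\eta^{1/5}.\tag{7.1}$$

**Step 2: so do regions enclosed by ordinary ones.** Call $y$ *enclosed* if it is $m_2$-good and there is an integer $1\le n\le L_2-1$ with the following property: all points within distance $3R_1$ of the shell $\{n\le|x-y|\le n+1\}$ are $m_1$-regular.

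Let $\lambda_y$ be the indicator that $y$ is enclosed. Using the least such $n$, put
$$\theta_y=\min\big(1,(n+1-|x-y|)_+\big).$$
On the support of $\varrho$, the gradient $\nabla\theta_y$ vanishes outside $\mathcal V$. Proposition 6 with $m=m_2$, together with (7.1), gives
$$\mathbb E\sum_y\lambda_y\int\theta_y^2\varrho\le CL_2^{-1}+\ell^C\eta^{1/5}\le C\ell^{-750}.$$
Let $\mathcal S$ be the ball $\{|x|\le N^2\}$ minus the unit balls centred at enclosed points. The first assertion follows.

**Step 3: most points are enclosed.** For $A\in\Omega$, write $A=A^0+g$ with $A^0\in\mathcal G_3$ and $\|\omega g\|_2<d_0$. By (R2), the shift by $g$ changes both $\mathsf r_{m_1}$ and $\mathsf r_{m_2}$ by at most 1 outside a union $\mathcal X$ of $C\ell^{18}N$ unit balls.

Suppose $|y|\le2N^2$ and $\operatorname{dist}(y,\mathcal X)>R_2$. Then $y$ is $m_2$-good. The points within distance $2L_2$ of $y$ that are not $m_1$-regular are covered by $\ell^3$ unit balls. These exclude at most $C\ell^3R_1\le\ell^9$ values of $n$, whereas $L_2=\ell^{750}$. So $y$ is enclosed.

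Thus at most $\ell^CN$ lattice points with $|y|\le2N^2$ fail to be enclosed. The unit balls about them cover $\mathcal S$. ∎

## 8. The current, and the end of the proof

Let $j=\Psi^\dagger\sigma\Psi$ be the current. For two-component spinors $|j|=\varrho$. Put $\bar j=S_\delta j$, so that $\mathbb E\|\bar j\|_1\le1$.

**Lemma 8.** We have
$$\mathbb E\|\bar j-j\|_1\le C\sqrt\eta,\qquad\mathbb E\|\operatorname{div}\bar j\|_1\le C\delta,\qquad\mathbb E\|\mathsf P\bar j\|_2\le C\sqrt\delta .$$

*Proof.* The first bound follows from the Cauchy–Schwarz inequality and
$$\mathbb E\mathbb E'\|\Psi_{A_\delta}-\Psi_A\|_2^2=2\langle\Psi,(1-S_\delta)\Psi\rangle\le C\delta N.$$
The second follows from $|\operatorname{div}j|\le2|\Psi||D\Psi|$.

For the third, let $F(A)=\langle\Psi_A,D\Psi_A\rangle$, and let $g\in\mathfrak h$ be a unit vector. Differentiating in the direction $g$ gives
$$\int j\cdot g=\partial_gF-2\operatorname{Re}\langle\partial_g\Psi_A,D\Psi_A\rangle .$$
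Given $A$, the covariance of $A_\delta$ is at least $c\delta$ on $\mathfrak h$. Gaussian integration by parts gives $\mathbb E'\partial_gF(A_\delta)=\mathbb E'[G\,F(A_\delta)]$, where $G$ is a centred Gaussian variable of variance at most $C/\delta$. A second integration by parts and the Cauchy–Schwarz inequality give
$$\mathbb E'\big[G^2\|\Psi_{A_\delta}\|_2^2\big]\le C\delta^{-1}S_\delta\|\Psi\|_2^2+4S_\delta\|\nabla_A\Psi\|_2^2 .$$
Taking the supremum over $g$, we obtain
$$\|\mathsf P\bar j\|_2\le C\big(S_\delta\|D\Psi\|_2^2\big)^{1/2}\big(\delta^{-1}S_\delta\|\Psi\|_2^2+S_\delta\|\nabla_A\Psi\|_2^2\big)^{1/2}.$$
By (5.1), the expectation is at most $C\delta(\delta^{-1}+N)^{1/2}\le C\sqrt\delta$. ∎

Lemma 4, Proposition 7 and Lemma 8 imply
$$\mathbb E\int_{\mathcal S^c}|\bar j|\le C\ell^{-750},\qquad\mathbb E\,1_\Omega\int_{\mathcal S}|\bar j|\to1 .\tag{8.1}$$
We now show that the last expectation tends to 0. From here on $m=m_2=\ell$. We repeatedly use $\ell^C\sqrt{N\delta}=\ell^C\sqrt\eta\to0$.

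**Step 1: $\int\bar j\cdot B$ is small.** On $\Omega$, the $R_2$-neighbourhood of $\mathcal S$ has volume at most $\ell^CN$. Apply the Cauchy–Schwarz inequality inside this neighbourhood and (5.2) outside it. This gives
$$\|\Gamma*\bar j\|_1\le\ell^C\sqrt N\,\|\mathsf P\bar j\|_2+C\ell^{48}\int_{\mathcal S^c}|\bar j|+N^{-1}\|\bar j\|_1 .$$
Hence $\mathbb E\,1_\Omega\|\Gamma*\bar j\|_1=o(1/\ell)$.

Write $A=A^0+g$ as in Section 7, with $B^0=\operatorname{curl}A^0$. Then
$$B=\operatorname{curl}g+\Gamma*B^0+(B^0)^\flat .$$
For $|x|\le N^3$ we have $|B^0|\le3\ell$ and $|(B^0)^\flat|\le3\ell^{-7}$. Everywhere, $|B^0|\le2N\langle x\rangle^2$. Since $\bar j$ is supported in $|x|\le N^2$, (5.2) makes the region $|x|>N^3$ negligible. Thus, on $\Omega$,
$$\Big|\int\bar j\cdot B\Big|\le d_0\|\mathsf P\bar j\|_2+3\ell\|\Gamma*\bar j\|_1+4\ell^{-7}\|\bar j\|_1 .$$
It follows that $\mathbb E\,1_\Omega|\int\bar j\cdot B|\to0$.

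**Step 2: $\bar j$ varies slowly.** Let $K(A)=\|p_A\Psi_A\|_2^2$ and $B_\delta=\operatorname{curl}A_\delta$. By (1.1),
$$S_\delta K=S_\delta\|D\Psi\|_2^2-\int\bar j\cdot B-\mathbb E'\int j(A_\delta)\cdot(B_\delta-B).$$
By exchangeability and (F3), the expected modulus of the last term is at most
$$\mathbb E\mathbb E'\int\varrho(x;A)\,|B_\delta-B|\,dx\le C\delta\sqrt N+C\sqrt\delta .$$
With Step 1, this gives $\mathbb E\,1_\Omega S_\delta K\to0$. Since $|\nabla j|\le C|\Psi||p_A\Psi|$, we obtain
$$\mathbb E\,1_\Omega\|\nabla\bar j\|_1\le C\big(\mathbb E\,1_\Omega S_\delta K\big)^{1/2}\to0.\tag{8.2}$$

**Step 3: the contradiction.** Fix a real Schwartz function $\phi$ with integral 1 and Fourier support in the unit ball. Then $\|\bar j-\phi*\bar j\|_1\le C\|\nabla\bar j\|_1$.

Split $\phi*\bar j$ into its transverse and longitudinal parts. Since $|k|^{-1}$ is locally square integrable in three dimensions,
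$$\|\phi*\bar j\|_2\le C\big(\|\mathsf P\bar j\|_2+\|\operatorname{div}\bar j\|_1\big).$$
Therefore, on $\Omega$,
$$\int_{\mathcal S}|\bar j|\le C\|\nabla\bar j\|_1+\ell^C\sqrt N\big(\|\mathsf P\bar j\|_2+\|\operatorname{div}\bar j\|_1\big).$$
By (8.2) and Lemma 8, $\mathbb E\,1_\Omega\int_{\mathcal S}|\bar j|\to0$. This contradicts (8.1). Theorem 2 follows, and with it Theorem 1. ∎
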